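\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathbb D}
\newcommand{\sZ}{s_{\mathbb Z}}
\newcommand{\g}{\mathfrak g}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Almost all lens spaces have large integral surgery number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $n$, the lens spaces obtained from the $3$-sphere by at most $n$ integral surgeries have density zero. Moreover, every positive integer is the integral surgery number of infinitely many lens spaces. The obstruction applies to all smooth fillings with trivial first homology, definite or not.
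\end{abstract}

\maketitle

\section{Introduction}

The \emph{integral surgery number} $\sZ(Y)$ of a closed oriented $3$-manifold is the least number of components in an integral surgery diagram of $Y$; see~\cite{Auckly}. Greene~\cite{Greene} determined the lens spaces with $\sZ=1$. Addressing a problem of Melvin, Golla and Kegel~\cite{GK} recently found a one-parameter family of lens spaces with $\sZ=3$, and asked whether $\sZ$ is bounded on lens spaces. Daemi, Liu, and Miller Eismeier~\cite{DLME} proved that $\sZ$ is unbounded on homology spheres, but their invariant vanishes on lens spaces of odd order.

We show that $\sZ$ tends to infinity on a set of lens spaces of density one. Let $\beta(Y)$ be the least value of $b_2(W)$ among compact, connected, oriented, smooth $4$-manifolds $W$ with $\partial W=Y$ and $H_1(W;\Z)=0$. Surgery traces show that $\beta\le\sZ$. Recall that the number of coprime pairs $0<q<p\le x$ is asymptotic to $3x^2/\pi^2$.

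\begin{theorem}\label{thm:main}
For every $n$, almost all lens spaces have $\sZ>n$. More precisely, for all but $O\big(x^2/(\log\log x)^{1/3}\big)$ coprime pairs $0<q<p\le x$,
\[
\sZ(L(p,q))\ \ge\ \beta(L(p,q))\ >\ \tfrac1{60}\log\log\log x .
\]
\end{theorem}

We also extend the existence statement of Golla and Kegel from $3$ to all values.

\begin{theorem}\label{thm:values}
For every $n\ge1$, infinitely many lens spaces have $\sZ=n$.
\end{theorem}

\subsection*{Lower bounds}

The proof has two parts. The first is an obstruction for a sparse set of lens spaces. We write $[a_1,\dots,a_N]^-$ for Hirzebruch--Jung continued fractions.

\begin{proposition}\label{prop:chains}
There is a constant $C_*\ge1$ with the following property. If $p/q=[a_1,\dots,a_N]^-$ with all $a_i\ge C_*N^3$, then $\beta(L(p,q))>\frac19\log_3N-1$.
\end{proposition}

As in the definite case~\cite{AMP}, we close up a filling with a plumbing. We then consider $SU(3)$-connections of small energy that are anti-self-dual away from the plumbing spheres and have prescribed holonomy along them. A relation among Whitehead products shows that the resulting moduli spaces cannot exist if the filling has small $b_2$.

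The second part passes from this sparse set to almost all lens spaces. If two continued fractions differ in a single block, then fillings of the two lens spaces combine, at bounded cost, to a filling that only sees the two blocks. Almost every continued fraction contains a block that can be changed in many ways, and at most one of the resulting lens spaces can have a small filling.

\begin{remark}
The use of a torsion Euler class to account for $b_2^+>0$ is modelled on the mod $2$ arguments of Donaldson~\cite{Donaldson}, Fr{\o}yshov~\cite{Froyshov}, and~\cite{DLME}. The effect of the intersection form on the torsion cohomology of spaces of connections was studied by Masbaum~\cite{Masbaum}. Section~\ref{s:whitehead} uses the ghost lemma~\cite{Christensen}, and imitates the theorem that there are no essential maps from $H\F_p$ to a finite spectrum~\cite{Margolis}.
\end{remark}

\subsection*{Upper bounds}

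The Euclidean algorithm gives a surgery diagram of $L(p,q)$ with $O(\log p)$ components. Our lower bounds are far from this, and we do not settle the following.

\begin{question}
Is $\sZ(L(p,q))\ge c\log p$ for some $c>0$ and almost all $(p,q)$? Is $\sZ(L(p,q))=N$ whenever $p/q=[a_1,\dots,a_N]^-$ with all $a_i$ large in terms of $N$?
\end{question}

\subsection*{Embeddings in closed 4-manifolds}

By Edmonds~\cite{Edmonds}, all lens spaces have locally flat embeddings in $\#^2(\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2)$. Golla and Kegel showed that infinitely many have no smooth embedding in this manifold. Obstructions for spin and for definite manifolds are given in~\cite{AGL,AMP}. Theorem~\ref{thm:main} has the following consequence.

\begin{theorem}\label{thm:embedding}
Let $M$ be a closed, connected, oriented, smooth $4$-manifold with $b_1(M)=0$. The lens spaces that embed smoothly in $M$ have density zero.
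\end{theorem}

\section{Instantons and spheres of large square}\label{s:instantons}

In this section and the next, $X$ is a closed, connected, oriented, smooth $4$-manifold with $H_1(X;\Z)=0$. It contains a \emph{chain} of embedded spheres $S_1,\dots,S_N$: consecutive spheres meet once, transversely, and the others are disjoint. We assume $a_i=S_i\cdot S_i\ge2$ and put
\[
b=b_2^+(X)-N\ge0 .
\]
Coefficients are in $\F=\Z/3\Z$ unless stated otherwise.

\subsection{Equivariance and local systems}

Let $G=SU(3)$, with Lie algebra $\g$. Let $\Gamma\cong(\Z/3\Z)^2\subset PU(3)$ be generated by $\operatorname{diag}(1,e^{2\pi i/3},e^{4\pi i/3})$ and a cyclic permutation matrix. It acts on $G$ by conjugation, fixing only the centre. The representation $\g\otimes\mathbb C$ is the sum of the eight non-trivial characters. Hence the Euler class of $\g$ is
\[
e=\pm t_1t_2(t_1+t_2)(t_1-t_2)\in H^8(B\Gamma),
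\]
where $t_1,t_2$ are the polynomial generators of $H^*(B\Gamma)$. It is not a zero divisor.

Let $T$ be a product of two spheres of odd dimension greater than $8b+1$, with the standard free $\Gamma$-action. Put $\bar T=T/\Gamma$, so that $e^b\ne0$ in $H^{8b}(\bar T)$. For a $\Gamma$-space $S$ we write $S_T=(S\times T)/\Gamma$, and similarly for maps.

A \emph{local system} on a space $S$ means a local system of chain complexes over $\F$, that is, a parametrised $H\F$-module~\cite{MS}. Its cohomology $H^j(S;\cL)$ is the group of homotopy classes of maps $\F\to\cL[j]$. A map $f\colon Z\to S$ defines a local system $\cC(f)=f_!\F$, whose stalks are the chains on the homotopy fibres, and an augmentation $\varepsilon\colon\cC(f)\to\F$. We use three standard facts.
\begin{itemize}
\item[(L1)] A homotopy commutative square from $f$ to $f'\colon Z'\to S'$, covering $g\colon S\to S'$, induces a map $\cC(f)\to g^*\cC(f')$ compatible with $\varepsilon$.
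\item[(L2)] If $\rho\in H^j(S)$ and $f^*\rho=0$, then $\rho\colon\cC(f)\to\cC(f)[j]$ is null. This is the projection formula.
\item[(L3)] If $f\colon(Z,\partial Z)\to(S,\partial S)$ is a map of compact oriented manifolds, then Poincar\'e duality turns $[Z]$ into a class in $H^{\dim S-\dim Z}(S;\cC(f))$ whose augmentation is dual to $f_*[Z]$.
\end{itemize}

Fix $x_0\in X$. Let $\cB$ be the Banach manifold of $L^6_1$ connections on the trivial $G$-bundle, modulo gauge transformations that are the identity at $x_0$. The group $\Gamma$ acts on $\cB$ by conjugation. Sweep out $S_i$ by latitudes, with its intersection points at the poles. Join the latitudes to $x_0$ by a meridian followed by a fixed path. Their holonomies form a based loop $\gamma_i(A)$ in $G$, and we obtain an equivariant map
\[
\gamma\colon\cB\to(\Omega G)^N .
\]
The goal of this section is the following result.

\begin{proposition}\label{prop:class}
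There is a universal constant $C_1$ with the following property. Let $K$ be a finite $\Gamma$-complex with a fixed base point. Let $u\colon K\to(\Omega G)^N$ be a based equivariant map whose loops $[0,1]\to G$ are all $\Lambda$-Lipschitz, with $\Lambda\ge1$. If $a_i\ge C_1N\Lambda^2$ for all $i$, then there is a class
\[
\sigma\in H^{8b}\big(K_T;u_T^*\cC(\gamma_T)\big)
\]
such that $\varepsilon(\sigma)$ restricts to $e^b$ on the base point section $\bar T\subset K_T$.
\end{proposition}

\subsection{A perturbed instanton equation}

Let $r$ be a universal integer, to be chosen in Lemma~\ref{lem:estimate}. Put $m_i=\lfloor a_i/r\rfloor$, which we may assume is at least $2$, and $M=\sum m_i$. Give $S_i$ the metric of a cylinder $[1,m_i-1]\times S^1$ with two standard caps. Each cap is cylindrical near its boundary and contains a flat disc of radius $2$ about its pole. We parametrise the latitudes, and the loop $\gamma_i$, by $[0,m_i]$.

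Cut the cylinder along the integer latitudes and the meridian. This divides $S_i$ into $m_i$ \emph{cells}, namely the two caps and $m_i-2$ rectangles. In each cell $c$ choose a small disc $\Delta_c$ in a standard position, away from $\partial c$ and from the flat polar discs. Choose integers $r\le r_c<2r$ whose sum over the cells of $S_i$ is $a_i$. A tubular neighbourhood of $S_i$ is then
\[
\Big(\big(S_i\setminus\textstyle\bigcup\Delta_c\big)\times D^2\Big)\cup\bigcup H_c ,
\]
where $H_c$ is the disc bundle over $\Delta_c$ with relative Euler number $r_c$. Use the product metric outside the $H_c$, and extend it over $H_c$ in a way that depends only on $r_c$ and on the shape of $c$. The plumbing identifications at the poles are isometries. Extend the metric arbitrarily to $X$.

Fix a $2$-form $\varpi$ of integral $1$ on $D^2$, supported in $\frac12D^2$. Fix a Thom form $\tau_c$ on $H_c$ that equals $\varpi$ near $\partial\Delta_c\times D^2$. Then
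\begin{equation}\label{eq:thom}
\|\tau_c^+\|^2-\|\tau_c^-\|^2=\int_{H_c}\tau_c\wedge\tau_c=r_c\ge r .
\end{equation}
Here and below, norms of forms are $L^2$ norms unless indicated.

Let $V_c$ be the disc bundle over a slight enlargement of $c$. It is a $4$-ball, isometrically immersed in $X$. Put $U_c=V_c\setminus H_c$. The sets $U_c$ miss every $H_{c'}$, and they cover each point of $X$ at most $\nu$ times, with $\nu$ universal. They have finitely many isometry types, \emph{independent of $r$}. Once $r$ is fixed, the pairs $(V_c,\tau_c)$ also have finitely many types.

Let $\lambda=(\lambda_c)\in\g^M$. Transport $\lambda_c$ with the connection $A$ along a fixed path from $x_0$ to $H_c$, and then along a standard radial family of paths in $H_c$. This gives a section $\lambda_c^A$ of the adjoint bundle over $H_c$. We study the equation
\begin{equation}\label{eq:asd}
F_A^+=\sum_c\lambda_c^A\,\tau_c^+ ,
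\end{equation}
where $\tau_c^+$ is extended by zero. Parallel transport depends smoothly on $A\in C^0$, and $L^6_1\subset C^0$ is compact. So \eqref{eq:asd} defines a smooth equivariant Fredholm section of a Banach bundle over $\cB\times\g^M$, with $L^6$ fibres. Its index is $8M-8b_2^+(X)$.

Finally, define $h\colon\cB\to G^{M-N}$ by $h_{i,t}(A)=\gamma_i(A)(t)$ for integers $0<t<m_i$. For $h\in G^{M-N}$ put $h_{i,0}=h_{i,m_i}=1$ and, using the Euclidean norm on matrices,
\[
\|h\|^2=\sum_{i=1}^N\sum_{t=1}^{m_i}|h_{i,t}-h_{i,t-1}|^2 .
\]

\subsection{An a priori estimate}

We use two consequences of Uhlenbeck's gauge fixing theorem and interior elliptic estimates; see~\cite{Uhlenbeck} and~\cite[Sections 2.3 and 4.4]{DK}. In both, the $L^2$ norm of the curvature is assumed small, and the constants depend only on the domain and on a chosen compact subset of its interior.
\begin{itemize}
\item[(U1)] On a Riemannian $4$-ball there is a gauge in which the connection form has $L^6_1$ norm, hence $C^0$ norm, at most $C(\|F_A\|+\|F_A^+\|_{L^\infty})$ on the compact subset.
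\item[(U2)] If $F_A^+=0$, then $|F_A|\le C\|F_A\|$ pointwise on the compact subset.
\end{itemize}

\begin{lemma}\label{lem:estimate}
There are universal constants $r$, $\epsilon_0$, $C$ such that every solution of~\eqref{eq:asd} with $E:=\|F_A^+\|\le\epsilon_0$ satisfies
\[
E\le C\|h(A)\|,\qquad |\gamma_i(A)(s)-\gamma_i(A)(s')|\le CE\quad\text{for }|s-s'|\le1 .
\]
\end{lemma}

\begin{proof}
The bundle is trivial, so $\|F_A^-\|=E$. Put $\eta_c=\|F_A\|_{V_c}$, so that $\sum\eta_c^2\le2\nu E^2$. In this proof $C$ may depend on $r$, but $C_0$ does not.

Since $\|F_A^+\|_{H_c}=|\lambda_c|\,\|\tau_c^+\|$, we have $|F_A^+|\le C\eta_c$ on $V_c$. By (U1) there is a gauge on $V_c$ whose connection form satisfies $|\alpha|\le C\eta_c$ on all the compact sets used below. This proves the second inequality. It also gives $|F_A-d\alpha|\le C\eta_c^2$ and
\[
\Big|\oint_{\partial c}\alpha\Big|\le\delta_c+C\eta_c^2 ,
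\]
where $\delta_c$ is the distance from $1$ of the holonomy around $\partial c$. For the $t$-th cell of $S_i$ we have $\delta_c=|h_{i,t}-h_{i,t-1}|$.

By Stokes' theorem,
\[
\int_{H_c}d\alpha\wedge\tau_c=\int_{z\in D^2}\Big(\oint_{\partial c\times z}\alpha\Big)\varpi-\int_{(c\setminus\Delta_c)\times D^2}d\alpha\wedge\varpi .
\]
The integrals of $\alpha$ over $\partial c\times z$ and $\partial c\times0$ differ by the integral of $d\alpha$ over an annulus in $\partial c\times\frac12D^2$. This set lies in the interior of $U_c$, where $F_A^+=0$ and (U2) applies. Therefore
\[
\Big|\int_{H_c}F_A\wedge\tau_c\Big|\le\delta_c+C_0\|F_A^-\|_{U_c}+C\eta_c^2 .
\]
We now fix $r>\nu C_0^2$.

In our gauge $\lambda_c^A$ is constant up to an error $C\eta_c^2$. Splitting $F_A\wedge\tau_c$ into its self-dual and anti-self-dual parts and using~\eqref{eq:asd}, we get
\[
\|\tau_c^+\|\,\|F_A^+\|_{H_c}\le\|\tau_c^-\|\,\|F_A^-\|_{H_c}+C_0\|F_A^-\|_{U_c}+\delta_c+C\eta_c^2 .
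\]
By~\eqref{eq:thom} there is a universal $\kappa<1$ with $\|\tau_c^-\|^2+\nu C_0^2\le\kappa^2\|\tau_c^+\|^2$. The Cauchy--Schwarz inequality gives
\[
\|F_A^+\|_{H_c}\le\kappa\big(\|F_A^-\|_{H_c}^2+\nu^{-1}\|F_A^-\|_{U_c}^2\big)^{1/2}+\delta_c+C\eta_c^2 .
\]
Taking $\ell^2$ norms over all cells yields $E\le\kappa E+\|h(A)\|+CE^2$. For small $\epsilon_0$ this is the first inequality.
\end{proof}

\subsection{The class of the moduli space}

\begin{proof}[Proof of Proposition~\ref{prop:class}]
Choose a small universal $\epsilon_1$ with $2C\epsilon_1<\epsilon_0$. Let
\[
\cU=\{h\in G^{M-N}:\|h\|\le\epsilon\},
\]
where $\epsilon\in[\epsilon_1,2\epsilon_1]$ is a regular value. Joining consecutive entries by shortest geodesics defines an equivariant map $\pi\colon\cU\to(\Omega G)^N$. Let $\cY$ be the set of solutions of~\eqref{eq:asd} with $E<\epsilon_0$ and $h(A)\in\cU$. By Lemma~\ref{lem:estimate}, the loops $\gamma(A)$ and $\pi(h(A))$ are uniformly close near $\cY$. So $\gamma$ and $\pi\circ h$ are equivariantly homotopic there.

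The set $\cY$ is compact. Indeed, on $\cY$ we have $E\le2C\epsilon_1<\epsilon_0$. Thus $\lambda$ is bounded and $F_A^+$ is uniformly bounded. We may take $\epsilon_0$ below the threshold of (U1) for almost Euclidean balls, so the curvature is bounded in $L^6$. By Uhlenbeck's compactness theorem, any sequence has a subsequence converging weakly in $L^6_1$, hence in $C^0$, up to gauge. The right-hand sides of~\eqref{eq:asd} then converge uniformly. The elliptic estimate in Coulomb gauge relative to the limit gives strong convergence.

Since $H^3(X;\Z)=0$ and $\pi_4(G)=0$, the based gauge group is connected. Hence $\pi_1(\cB_T)=\Gamma$ has odd order, and the determinant line is orientable. Take a finite-dimensional reduction of~\eqref{eq:asd} near $\cY_T\subset(\cB\times\g^M)_T$ and perturb it generically. We obtain a compact oriented manifold $Y$, arbitrarily close to $\cY_T$, and a map
\[
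h_T\colon(Y,\partial Y)\to(\cU_T,\partial\cU_T),\qquad\dim\cU_T-\dim Y=8b .
\]
By (L3) and (L1), this defines a class $\sigma'\in H^{8b}(\cU_T;\pi_T^*\cC(\gamma_T))$.

We compute $\varepsilon(\sigma')$ over the fixed point $\mathbf 1\in\cU$. It is the push-forward to $\bar T$ of the localised Euler class of the system consisting of~\eqref{eq:asd} and $h(A)=\mathbf 1$. By Lemma~\ref{lem:estimate}, its solutions are the flat connections, with $\lambda=0$. They form the space $\operatorname{Hom}(\pi_1X,G)=\{\theta\}\sqcup R$, in which the trivial connection $\theta$ is isolated because $b_1(X)=0$. Each part contributes a class coming from $H^{8b}(B\Gamma)$.

A representation fixed by $\Gamma$ is central, hence trivial. So $\Gamma$ has no fixed point near $R$. By Borel's localisation theorem, the contribution of $R$ is killed by a power of $e$, and therefore vanishes.

At $\theta$ the linearised system is a real operator of index $-b$ tensored with $\g$. Its Kuranishi model is thus an equivariant map $\g^j\to\g^{j+b}$ with an isolated zero. This map pulls the Thom class back to $\sigma_\theta$ times the Thom class, where $\sigma_\theta$ is the contribution of $\theta$. Restricting to the origin gives $\sigma_\theta e^j=\pm e^{j+b}$. With a suitable orientation, $\varepsilon(\sigma')$ therefore restricts to $e^b$.

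Finally, sample the $i$-th loop of $u$ at the times $t/m_i$. This gives a based equivariant map $u'\colon K\to G^{M-N}$ with $\|u'\|^2\le\sum\Lambda^2/m_i\le2r/C_1$. For large $C_1$ it takes values in $\cU$, and $\pi\circ u'$ is uniformly close to $u$, hence equivariantly homotopic to it. Take $\sigma=(u'_T)^*\sigma'$.
\end{proof}

\section{Whitehead products and the second Betti number}\label{s:whitehead}

We now turn Proposition~\ref{prop:class} into an obstruction.

\begin{theorem}\label{thm:closed}
There is a constant $C_*\ge1$ with the following property. Suppose that the classes $[S_i]$ are part of a basis of $H_2(X;\Z)$, and that $a_i\ge C_*N^3$ for all $i$. Put $n=b_2(X)-N$. Then
\[
N\le110\,(n+1)\,3^{8b}.
\]
\end{theorem}

\subsection{Whitehead products}

For a based complex $S$, let $\cB(S)=\operatorname{Map}_*(S,BG)$. The universal bundle identifies $\cB$ with a component of $\cB(X)$, up to weak equivalence. Under the clutching equivalence $\cB(S^2)\simeq\Omega G$, the map $\gamma$ becomes restriction to the spheres $S_i$. These identifications are natural for automorphisms of $G$, so they hold fibrewise over $\bar T$.

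Put $B=\cB(S^3)\simeq\Omega^2G$, a connected homotopy commutative loop space. The Whitehead product $S^3\to S^2\vee S^2$ induces a map
\[
\phi\colon\Omega G\times\Omega G\to B .
\]
Whitehead products are bilinear, so $\phi$ is additive in each variable up to homotopy. Let $\iota\colon S^2\to\Omega G$ be a generator of $\pi_2$. Then $\phi\circ(\iota\times\iota)$ is null on $S^2\vee S^2$, so it factors through a map $y\colon S^4\to B$.

\begin{lemma}\label{lem:phi}
The map $\phi$ is zero on homology in degrees greater than $24$. The Hurewicz image of $y$ is not nilpotent in the Pontryagin ring $H_*(B)$.
\end{lemma}

\begin{proof}
At the prime $3$ we have $G\simeq S^3\times S^5$. So $H_*(\Omega G)=\F[x_2,x_4]$, with primitive generators of degrees $2$ and $4$. Write $v\circ w=\phi_*(v\otimes w)$. Additivity gives $(v_1v_2)\circ w=\sum(v_1\circ w')(v_2\circ w'')$, where $\sum w'\otimes w''$ is the coproduct of $w$, and similarly in the other variable. In particular $x_i\circ w=0$ if $w=1$ or if $w$ is decomposable. It follows that $(x_{i_1}\cdots x_{i_l})\circ(x_{j_1}\cdots x_{j_m})$ vanishes unless $l=m$, in which case it equals
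\[
\sum_{\pi\in\Sigma_l}\ \prod_{t=1}^l x_{i_t}\circ x_{j_{\pi(t)}} .
\]
If a generator occurs three times on one side, this sum is a multiple of $3!$, hence zero. Otherwise each side has degree at most $12$. This proves the first claim.

We have $\pi_4(B)=\pi_6(G)=\Z/6\Z$. Suppose that $2y=0$. Then the family of bundles on $S^2\vee S^2$ given by $2\iota\times\iota$ extends over $S^2\times S^2$. This produces a $G$-bundle on $(S^2)^4$ with
\[
c_2=\pm2\mu_1\mu_3\pm\mu_2\mu_4+j\mu_1\mu_2
\]
for some $j$, where the $\mu_i$ are the generators of degree $2$. So $c_2^2\ne0$ modulo $3$. But $P^1c_2=c_2^2$ in $H^*(BSU(3))$, while the Steenrod power $P^1$ vanishes on $(S^2)^4$. Hence $y$ is non-zero at the prime $3$.

The $3$-primary part of $\pi_4(B)$ comes from the factor $\Omega^2S^3$. This factor is the product of $S^1$ and a space that is $3$-connected at the prime $3$, so $y$ has non-zero Hurewicz image. The group $H_4(\Omega^2S^3)$ is spanned by a polynomial generator of the free graded commutative algebra $H_*(\Omega^2S^3)$; see~\cite[Part III]{CLM}.
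\end{proof}

Assume now the hypotheses of Theorem~\ref{thm:closed}. The plus construction $X\to X^+$ is a homology equivalence to a simply connected complex. Since $BG$ is simply connected, $\cB(X^+)\to\cB(X)$ is a weak equivalence. Choose a basis $z_1,\dots,z_{N+n}$ of $\pi_2(X^+)=H_2(X;\Z)$ with $z_i=[S_i]$ for $i\le N$. Let $\Theta$ be the unimodular matrix of the cup product in the dual basis.

Up to homotopy, $X^+$ is a wedge of $2$-spheres with one $4$-cell attached, and twice the attaching map is $\sum_{i,j}\Theta_{ij}[z_i,z_j]$; see~\cite{Milnor}. Collecting the terms that involve an index greater than $N$, we obtain classes $z_j'$ with
\[
\sum_{i,j\le N}\Theta_{ij}[z_i,z_j]=\sum_{j=1}^n[z_{N+j},z_j']\quad\text{in }\pi_3(X^+).
\]
Applying $\cB(-)$ gives a square that commutes up to equivariant homotopy:
\begin{equation}\label{eq:square}
\begin{array}{ccc}
\cB(X^+)&\longrightarrow&(\Omega G)^{2n}\\[2pt]
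{\scriptstyle\gamma}\big\downarrow\ &&\ \big\downarrow{\scriptstyle f}\\[2pt]
(\Omega G)^N&\stackrel{\Phi}{\longrightarrow}&B.
\end{array}
\end{equation}
Here $\Phi(u)=\sum_{i,j\le N}\Theta_{ij}\phi(u_i,u_j)$, and $f$ is a sum of $n$ copies of $\phi$. By Lemma~\ref{lem:phi},
\begin{equation}\label{eq:vanish}
f^*=0\quad\text{in degrees greater than }24n .
\end{equation}

\subsection{A test family}\label{ss:test}

Let $k\ge1$ satisfy $2k+1\le N-n$. The block $\Theta'=(\Theta_{ij})_{i,j\le N}$ has rank at least $N-n$ modulo $3$. Every non-degenerate form of rank at least $3$ over $\F$ splits off a hyperbolic plane. So there is an $N\times2k$ matrix $c$, with entries in $\{0,\pm1\}$, such that $c^T\Theta'c$ is congruent modulo $3$ to a sum of $k$ blocks $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

Let $\Gamma_+\wedge S^2$ be the wedge of nine spheres permuted by $\Gamma$, and put
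\[
K=(\Gamma_+\wedge S^2)^{2k}.
\]
Represent $\iota$ by a smooth family of loops and extend it equivariantly to $\Gamma_+\wedge S^2$. Composing with the projections gives maps $v_1,\dots,v_{2k}\colon K\to\Omega G$. Define $u\colon K\to(\Omega G)^N$ by the pointwise products $u_i=\prod_jv_j^{c_{ij}}$. This map is based and equivariant, and its loops are $C_2N$-Lipschitz for a universal $C_2\ge1$. We set
\[
C_*=\max(1,C_1C_2^2),\qquad g=\Phi\circ u\colon K\to B ,
\]
so that Proposition~\ref{prop:class} applies to $u$.

For the rest of this subsection we forget the action. Let $J=\Omega S^5$, and let $\bar y\colon J\to B$ be the loop map extending $y$. The ring $\D=H^*(J)$ is a divided power algebra, with basis $\xi_0,\xi_1,\dots$ and $\deg\xi_j=4j$.

Since $G$ is connected, $v_j$ is homotopic to $\iota\circ\pi_j$, where $\pi_j\colon K\to S^2$ is the $j$-th projection followed by the fold map. By additivity, $g$ is the sum of the maps $y\circ(\pi_i\wedge\pi_j)$ with multiplicities $(c^T\Theta'c)_{ij}$. Forming the same sum in $J$ gives a map $g'\colon K\to J$ with $g\simeq\bar y\circ g'$.

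Let $\mu_j$ be the pull-back under $\pi_j$ of the generator of $H^2(S^2;\Z)$, and put $\omega_j=2\mu_{2j-1}\mu_{2j}$. Integrally, $g'^*\xi_1=\omega_1+\dots+\omega_k+3w$, where $w$ is a sum of classes of square zero. The integral cohomology of $K$ is torsion-free, so taking divided powers and reducing modulo $3$ gives
\begin{equation}\label{eq:action}
g'^*\xi_j=\sum_{i_1<\dots<i_j}\omega_{i_1}\cdots\omega_{i_j}.
\end{equation}

\begin{lemma}\label{lem:free}
There is a map from a free graded $\D$-module to $H^*(K)$ that is bijective in degrees at most $2k$.
\end{lemma}

\begin{proof}
Let $\D_l[t]$ be the quotient of $\D$ by the $\xi_j$ with $j>l$, shifted so that its generator has degree $t$. By~\eqref{eq:action}, $H^*(K)$ is the $k$-th tensor power of $H^*((\Gamma_+\wedge S^2)^2)$, with $\D$ acting through the coproduct $\xi_j\mapsto\sum\xi_i\otimes\xi_{j-i}$. Each factor is the sum of $\D_1[0]$ and copies of $\D_0[2]$ and $\D_0[4]$.

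In $\D_l[t]\otimes\D_1[0]$, the element $1\otimes1$ generates a copy of $\D_{l+1}[t]$. The quotient is $\D_{l-1}[t+4]$, or zero if $l=0$. By induction on $k$, the module $H^*(K)$ has a filtration with quotients $\D_l[t]$ satisfying $t+2l\ge2k$. Each of these agrees with a free module in degrees at most $t+4l$, hence in degrees at most $2k$. Lifts of their generators define the required map.
\end{proof}

\begin{lemma}\label{lem:injective}
Let $\cL$ be a local system on $J$ whose stalks have homology in degrees $0,\dots,m$. Let $s$ be a power of $3$, and let $j\ge0$ satisfy
\[
j+m+1<4s,\qquad j+m+4s<2k .
\]
Then multiplication by $g'^*\xi_s$ is injective on $H^j(K;g'^*\cL)$.
\end{lemma}

\begin{proof}
Let $V'$ be the span of the free generators in Lemma~\ref{lem:free}. Cup product with cocycles representing them gives a map
\[
C^*(J;\cL)\otimes V'\to C^*(K;g'^*\cL).
\]
Since $J$ is simply connected, the Postnikov layers of $\cL$ are constant. For each layer, the cone of this map has no cohomology in degrees less than $2k-m$. The same then holds for $\cL$, so the map is bijective on cohomology in these degrees. It therefore suffices to show that $\xi_s$ is injective on $H^i(J;\cL)$ for $i\le j$.

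The algebra $C^*(J)$ is quasi-isomorphic to $\D$. To see this, use Moore loops and normalised chains, and represent the generator of $H_4(J)$ by a simplex with constant boundary. This is a primitive cycle. The polynomial algebra on it maps to $C_*(J)$ by a quasi-isomorphism of coalgebras, which we dualise.

By the Postnikov filtration, $C^*(J;\cL)$ is then quasi-isomorphic to a differential module $(\D\otimes V,\partial)$, with $V$ in degrees $-m,\dots,0$. The coefficients of $\partial$ have degree at most $m+1<4s$. As $s$ is a power of $3$, we have a decomposition of algebras $\D=\D'\otimes\D''$, where $\D'$ has basis $\xi_0,\dots,\xi_{s-1}$ and $\D''$ has basis $\xi_0,\xi_s,\xi_{2s},\dots$. The coefficients of $\partial$ lie in $\D'$, so
\[
H^*(J;\cL)=H^*(\D'\otimes V,\partial)\otimes\D''.
\]
A class of degree less than $4s-m$ has the form $v\otimes\xi_0$. Its product with $\xi_s$ is $v\otimes\xi_s$, which is non-zero if $v$ is.
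\end{proof}

\subsection{The obstruction}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Put $d=8b$, so $d\le8n$. Let $s_0$ be the least power of $3$ greater than $6n$, so $s_0\le18n+1$. Define
\[
s_j=3^js_0,\qquad l_j=2(s_j-s_0),\qquad k=s_{d+1},
\]
and note that $l_{j+1}=l_j+4s_j$. It suffices to prove $N\le n+2k$, because $n+2k\le110(n+1)3^d$.

Suppose that $N>n+2k$, and take $K$ and $g$ as in Section~\ref{ss:test}. Let $\cM=\cC(f_T)$, a local system on $B_T$. Proposition~\ref{prop:class}, the square~\eqref{eq:square}, and (L1) give a class in $H^d(K_T;g_T^*\cM)$ whose augmentation restricts to $e^b$ on $\bar T$. Let $\cM_j$ be the Postnikov truncation of $\cM$ to homological degrees at most $l_j$, and let $\sigma_j\in H^d(K_T;g_T^*\cM_j)$ be the image of this class.

We claim that on a fibre of $K_T\to\bar T$ the maps
\begin{equation}\label{eq:ghost}
H^i(K;g^*\cM_{j+1})\to H^i(K;g^*\cM_j),\qquad0\le i,j\le d,
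\end{equation}
are zero. By Lemma~\ref{lem:phi} there is a class $\rho\in H^{4s_j}(B)$ with $\bar y^*\rho=\xi_{s_j}$. By~\eqref{eq:vanish} and (L2), the composite
\[
\cM\to\cM_{j+1}\to\cM_j\xrightarrow{\ \rho\ }\cM_j[4s_j]
\]
is null over $B$. Its target has homology in degrees at most $l_{j+1}$, so the map from $\cM_{j+1}$ is already null. Hence $g^*\rho=g'^*\xi_{s_j}$ kills the image of~\eqref{eq:ghost}. On the other hand, $d<2s_0$ gives
\[
i+l_j+1<4s_j,\qquad i+l_j+4s_j\le d+l_{d+1}<2k .
\]
So $g^*\rho$ is injective on the target by Lemma~\ref{lem:injective}, and the claim follows.

Next we show, by induction on $i=-1,0,\dots,d$, that $\sigma_{d-i}$ vanishes over the $i$-skeleton of $\bar T$. The case $i=-1$ is empty. Suppose that $\sigma_{d-i+1}$ vanishes over the $(i-1)$-skeleton. Over the $i$-skeleton it then comes from a relative group. This group is a product of copies of $H^{d-i}(K;g^*\cM_{d-i+1})$, one for each $i$-cell. By the claim, it maps to zero when we pass to $\cM_{d-i}$. This completes the induction.

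Thus $\sigma_0$ vanishes over the $d$-skeleton. The augmentation factors through $\cM_0$, so $e^b$ vanishes on the $d$-skeleton of $\bar T$. This contradicts $e^b\ne0$ in $H^d(\bar T)$.
\end{proof}

\section{Applications to lens spaces}\label{s:applications}

Write $P(c_1,\dots,c_l)$ for the linear plumbing of spheres with Euler numbers $c_i$. If $p/q=[a_1,\dots,a_N]^-$, then $L(p,q)=\partial P(-a_1,\dots,-a_N)$. Deleting a vertex from a plumbing changes its boundary by one integral surgery.

\begin{proof}[Proof of Proposition~\ref{prop:chains}]
Let $W$ be a filling of $L(p,q)$ with $H_1(W;\Z)=0$ and $b_2(W)=n$. Put $P=P(a_1,\dots,a_N)$ and $X=W\cup P$. Then $H_1(X;\Z)=0$, $b_2(X)=N+n$, and $b=b_2^+(W)\le n$. The map $H_2(P;\Z)\to H_2(X;\Z)$ is injective. Its cokernel embeds in $H_2(W,\partial W;\Z)\cong H^2(W;\Z)$, which is torsion-free. So Theorem~\ref{thm:closed} applies, and
\[
N\le110(n+1)3^{8n}<3^{9n+5}.\qedhere
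\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:values}]
Let $N=3^{9(n+1)}$, and let $a\ge C_*N^3$ be an integer. For $0\le j\le N$, let $L_j$ be the boundary of the linear plumbing of $j$ spheres of square $-a$. Then $\sZ(L_0)=0$ and $\sZ(L_j)\le\sZ(L_{j-1})+1$. Proposition~\ref{prop:chains} gives $\sZ(L_N)>n$. Hence $\sZ(L_j)=n$ for some $j\ge1$. This lens space has order at least $a$, and $a$ can be arbitrarily large.
\end{proof}

\subsection{Exchanging blocks}

\begin{lemma}\label{lem:beta}
Let $Y$ and $Y'$ be rational homology spheres.
\begin{enumerate}
\item We have $\beta(-Y)=\beta(Y)$ and $|\beta(Y\#Y')-\beta(Y)|\le\beta(Y')$.
\item If $Y$ and $Y'$ differ by one integral surgery, then $|\beta(Y)-\beta(Y')|\le1$.
\item If $Y$ bounds a connected oriented smooth $W$, and $H_1(W;\Z)$ is generated by $j$ elements, then $\beta(Y)\le b_2(W)+2j$.
\item Every lens space $L$ satisfies $\beta(L\#{-L})\le2$.
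\end{enumerate}
\end{lemma}

\begin{proof}
Reversing orientations gives the first part of (1), and boundary connected sums give $\beta(Y\#Y')\le\beta(Y)+\beta(Y')$. Conversely, glue fillings of $Y\#Y'$ and of $-Y'$ along a punctured copy of $Y'$. The result bounds $Y$. By the Mayer--Vietoris sequence its first homology vanishes, and the second Betti numbers add.

For (2), attach a $2$-handle. For (3), surger $j$ circles generating $H_1(W;\Z)$. Each surgery raises the Euler characteristic by $2$, and the final manifold has $b_2=\chi-1$. For (4), apply (3) to the product of a punctured $L$ with an interval.
\end{proof}

A \emph{word} is a finite sequence $\mathbf d=(d_1,\dots,d_l)$ of positive integers. We write concatenation as a product. Let $L(\mathbf d)=\partial P(-d_1,d_2,-d_3,\dots)$. This is $L(p,q)$, where
\[
\frac pq=d_1+\cfrac1{d_2+\cfrac1{\ddots+\cfrac1{d_l}}}=[d_1,-d_2,d_3,\dots]^- .
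\]

\begin{proposition}\label{prop:exchange}
Let $\mathbf u$ and $\mathbf v$ be non-empty words, and let $a\ge C_*(2k+1)^3$ with $k\ge1$. Put $\mathbf d=\mathbf u\,(a,1)^k\,\mathbf v$ and $\mathbf d'=\mathbf u\,(1,a)^k\,\mathbf v$. Then
\[
\beta(L(\mathbf d))+\beta(L(\mathbf d'))>\tfrac19\log_3k-10 .
\]
\end{proposition}

\begin{proof}
Let $R=L((a,1)^k)=\partial P(-a,1,\dots,-a,1)$. Reading the chain backwards shows that $L((1,a)^k)=-R$. In both $\mathbf d$ and $\mathbf d'$, delete the vertices given by the last letter of $\mathbf u$ and the first letter of $\mathbf v$. This turns $L(\mathbf d)$ into $Y\#{\pm R}$ and $L(\mathbf d')$ into $Y\#{\mp R}$. Here $Y$ is the same sum of two lens spaces in both cases, where we allow $S^3$ as a summand.

So $L(\mathbf d)\#{-L(\mathbf d')}$ is four integral surgeries away from $(Y\#{-Y})\#{\pm(R\#R)}$. Lemma~\ref{lem:beta} gives $\beta(Y\#{-Y})\le4$, and therefore
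\[
\beta(R\#R)\le\beta(L(\mathbf d))+\beta(L(\mathbf d'))+8 .
\]
Join the two chains for $R$, at their ends of weight $1$, by a new vertex of weight $-a$. Then blow down all the vertices of weight $1$. We obtain a linear chain of $2k+1$ vertices, each of weight less than $-a$. Its boundary is one integral surgery away from $R\#R$, and Proposition~\ref{prop:chains} applies to it. Hence $\beta(R\#R)>\frac19\log_3k-2$.
\end{proof}

\subsection{Counting continued fractions}

Write $p(\mathbf d)$ for the numerator $p$ above, with $p(\emptyset)=1$. We recall some elementary facts; see~\cite{Khinchin}. The number $p(\mathbf d)$ is unchanged if $\mathbf d$ is reversed, and
\begin{equation}\label{eq:continuant}
p(\mathbf u)p(\mathbf v)\le p(\mathbf{uv})\le2p(\mathbf u)p(\mathbf v).
\end{equation}
Each rational number greater than $1$ comes from exactly two words. So at most $2x^2$ words have $p(\mathbf d)\le x$. The numbers in $(0,1)$ whose partial quotients begin with $\mathbf u$ form an interval $I(\mathbf u)$, of length
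\begin{equation}\label{eq:length}
\tfrac12\,p(\mathbf u)^{-2}\le|I(\mathbf u)|\le p(\mathbf u)^{-2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $x$ be large, and put
\[
N=\big\lfloor(\log\log x)^{1/3}\big\rfloor,\qquad a=\lceil27C_*N^6\rceil .
\]
Call a word $\mathbf d$ \emph{exceptional} if $p(\mathbf d)\le x$ and $\beta(L(\mathbf d))\le\frac1{18}\log_3N-5$. Since $54\log3<60$, this threshold exceeds $\frac1{60}\log\log\log x$ for large $x$. So it suffices to show that there are $O(x^2/N)$ exceptional words. Consider the \emph{blocks}
\[
\mathbf w_i=(2)\,(a,1)^{iN}\,(1,a)^{(N-i)N}\,(3),\qquad0\le i\le N .
\]
They all have length $m=2N^2+2$. The letter $2$ occurs only at the start of a block, so two occurrences of blocks in a word never overlap.

We first count the exceptional words that contain a block. Declare two words containing a block to be equivalent if one is obtained from the other by replacing its first block by another block. Since blocks do not overlap, the new block is again the first one. So this is an equivalence relation, and each class has exactly $N+1$ elements.

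Two distinct words in a class have the form $\mathbf u(a,1)^k\mathbf v$ and $\mathbf u(1,a)^k\mathbf v$, with $\mathbf u$ and $\mathbf v$ non-empty and $N\le k\le N^2$. By Proposition~\ref{prop:exchange}, they are not both exceptional. By~\eqref{eq:continuant} and reversal symmetry, their numerators differ by a factor of at most $4$. Thus distinct exceptional words lie in distinct classes, and every word in these classes has numerator at most $4x$. So at most $32x^2/(N+1)$ exceptional words contain a block.

It remains to count the words with $p(\mathbf d)\le x$ that contain no block. Put $l=\lfloor\frac14\log_3x\rfloor$. Since $p(\mathbf d)\ge\prod d_i$, the number of words of length less than $l$ with $p(\mathbf d)\le x$ is at most
\[
x^{3/2}\sum_{j<l}\zeta(3/2)^j\le x^{3/2}\,3^l\le x^{7/4}.
\]
Every other word without a block begins with a word $\mathbf u$ of length $l$ that avoids $\mathbf w_0$. By~\eqref{eq:continuant} and~\eqref{eq:length}, at most $2(x/p(\mathbf u))^2\le4x^2|I(\mathbf u)|$ words with numerator at most $x$ begin with a given $\mathbf u$. The same inequalities show that, for every word $\mathbf v$,
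\[
|I(\mathbf v\mathbf w_0)|\ge\delta\,|I(\mathbf v)|,\qquad\delta=\tfrac18\,p(\mathbf w_0)^{-2}.
\]
Apply this to the successive segments of length $m$. The intervals $I(\mathbf u)$ in question then have total length at most $(1-\delta)^{\lfloor l/m\rfloor}$. Now $\log p(\mathbf w_0)=O(N^2\log N)=o(\log\log x)$, so $\delta\lfloor l/m\rfloor=(\log x)^{1-o(1)}$.

Altogether, the number of exceptional words is at most
\[
\frac{32x^2}{N+1}+x^{7/4}+4x^2\exp\big(-(\log x)^{1-o(1)}\big)=O(x^2/N).\qedhere
\]
\end{proof}

\section{Smooth embeddings in a fixed 4-manifold}

\begin{proof}[Proof of Theorem~\ref{thm:embedding}]
Suppose that $H_1(M;\Z)$ is generated by $j$ elements, and let $L\subset M$ be a smoothly embedded lens space. Since $b_1(M)=0$, it separates $M$ into two pieces $W_1$ and $W_2$. The Mayer--Vietoris sequence gives $b_2(W_1)\le b_2(M)$, and contains the exact sequence
\[
H_1(L;\Z)\to H_1(W_1;\Z)\oplus H_1(W_2;\Z)\to H_1(M;\Z)\to0 .
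\]
So $H_1(W_1;\Z)$ is generated by $j+1$ elements. Lemma~\ref{lem:beta} gives $\beta(L)\le b_2(M)+2j+2$. This bound depends only on $M$, so Theorem~\ref{thm:main} applies.
\end{proof}

\section{No single block obstructs small fillings}

One might hope to deduce Theorem~\ref{thm:main} by showing that $\beta$ is large whenever the continued fraction contains a suitable block. This is impossible, which is why the proof compares different lens spaces.

\begin{proposition}
Every word occurs in the continued fraction of infinitely many lens spaces with $\beta\le3$.
\end{proposition}

\begin{proof}
After appending a letter if necessary, we may assume that the word $\mathbf d$ has even length. For any $j\ge1$, deleting the middle vertex turns $L(\mathbf d\,(j)\,\mathbf d)$ into $L(\mathbf d)\#{-L(\mathbf d)}$. Now apply parts (2) and (4) of Lemma~\ref{lem:beta}.
\end{proof}

\begin{thebibliography}{DLME26}

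\bibitem[AGL17]{AGL} P. Aceto, M. Golla, and K. Larson, \emph{Embedding 3-manifolds in spin 4-manifolds}, J. Topol. \textbf{10} (2017), 301--323.

\bibitem[AMP25]{AMP} P. Aceto, D. McCoy, and J. Park, \emph{Definite fillings of lens spaces}, J. Differential Geom. \textbf{131} (2025), 1--41.

\bibitem[Auc97]{Auckly} D. Auckly, \emph{Surgery numbers of 3-manifolds: a hyperbolic example}, Geometric topology (Athens, GA, 1993), Amer. Math. Soc., 1997, 21--34.

\bibitem[Chr98]{Christensen} J. D. Christensen, \emph{Ideals in triangulated categories: phantoms, ghosts and skeleta}, Adv. Math. \textbf{136} (1998), 284--339.

\bibitem[CLM76]{CLM} F. R. Cohen, T. J. Lada, and J. P. May, \emph{The homology of iterated loop spaces}, Lecture Notes in Math. 533, Springer, 1976.

\bibitem[DLME26]{DLME} A. Daemi, X. Liu, and M. Miller Eismeier, \emph{Instantons, indefinite 4-manifolds, and Dehn surgery}, arXiv:2608.27904.

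\bibitem[Don86]{Donaldson} S. K. Donaldson, \emph{Connections, cohomology and the intersection forms of 4-manifolds}, J. Differential Geom. \textbf{24} (1986), 275--341.

\bibitem[DK90]{DK} S. K. Donaldson and P. B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem[Edm05]{Edmonds} A. L. Edmonds, \emph{Homology lens spaces in topological 4-manifolds}, Illinois J. Math. \textbf{49} (2005), 827--837.

\bibitem[Fr{\o}23]{Froyshov} K. A. Fr{\o}yshov, \emph{Mod 2 instanton homology and 4-manifolds with boundary}, preprint, 2023.

\bibitem[GK26]{GK} M. Golla and M. Kegel, \emph{Lens spaces that cannot be obtained by two integral surgeries}, arXiv:2610.16431.

\bibitem[Gre13]{Greene} J. E. Greene, \emph{The lens space realization problem}, Ann. of Math. \textbf{177} (2013), 449--511.

\bibitem[Khi64]{Khinchin} A. Ya. Khinchin, \emph{Continued fractions}, University of Chicago Press, 1964.

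\bibitem[Mar74]{Margolis} H. R. Margolis, \emph{Eilenberg--Mac Lane spectra}, Proc. Amer. Math. Soc. \textbf{43} (1974), 409--415.

\bibitem[Mas91]{Masbaum} G. Masbaum, \emph{On the cohomology of the classifying space of the gauge group over some 4-complexes}, Bull. Soc. Math. France \textbf{119} (1991), 1--31.

\bibitem[MS06]{MS} J. P. May and J. Sigurdsson, \emph{Parametrized homotopy theory}, Math. Surveys Monogr. 132, Amer. Math. Soc., 2006.

\bibitem[Mil58]{Milnor} J. Milnor, \emph{On simply connected 4-manifolds}, Symposium internacional de topolog\'ia algebraica, Mexico City, 1958, 122--128.

\bibitem[Uhl82]{Uhlenbeck} K. K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982), 31--42.

\end{thebibliography}

\end{document}
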